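\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fj{{\mathfrak j}}
\def\dra{\dashrightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Degree 4 Del Pezzo fibrations]{On the birational classification of degree 4 Del Pezzo fibrations}
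\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Mori fiber structures on a degree 4 Del Pezzo surface fibration of large height, over a base of any dimension, and deduce a birational classification of these varieties. The constant in our criterion is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon X\to B$ be a fibration of complex projective varieties whose generic fiber $X_K$, over $K=\bC(B)$, is a smooth intersection of two quadrics in $\bP^4$ of Picard rank one. The determinant of the pencil of quadrics is a binary quintic. Its invariants define a rational map
\[
\mu\colon B\dra \bP(1,2,3)
\]
to the moduli space studied by Mabuchi and Mukai \cite{MM}. After blowing up, we may suppose that $B$ is smooth and that $\mu$ is a morphism. The class $\lambda=\mu^*\cO(1)$ measures the variation of the fibers. When $B$ is a curve, its degree $h$ is the \emph{height} of the fibration.

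Hassett, Kresch, and Tschinkel \cite{HKT} proved that the families over $\bP^1$ with square-free discriminant and maximal monodromy form an irreducible space for every even $h\ge 12$. This is a classification up to isomorphism. The total spaces are Mori fiber spaces, so one would like to know which of them are birational, and what other Mori fiber structures they carry. The rational ones were determined by Alexeev \cite{Al} and Shramov \cite{Sh}, but the Prym varieties used there do not describe birational maps.

The model for such results is Sarkisov's theorem \cite{Sa}: a standard conic bundle over a surface $S$, with discriminant $\Delta$, is birationally rigid if $4K_S+\Delta$ is effective. Pukhlikov \cite{Pu1} proved rigidity theorems for Del Pezzo fibrations of degree at most $3$ over $\bP^1$; see also \cite{Co,Gr}. The problem for Del Pezzo fibrations over bases of higher dimension is recorded as open in \cite{Pu2}. Over $\bP^1$, degree $4$ is the remaining case in which the total space can be irrational. It differs from the others because the generic fiber is not rigid. Blowing up a section produces a conic bundle, and this conic bundle never satisfies Sarkisov's condition.

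In this paper we prove an analogue of Sarkisov's theorem in degree $4$. Suppose that
\begin{equation}
\label{eqn.cond}
28K_B+\lambda\quad\text{is pseudoeffective.}
\end{equation}
Then every birational map from $X$ to a Mori fiber space is compatible with the projection to $B$. The generic fiber of the target is either $X_K$ or one specific conic. Hence $X$ is birational to another fibration of the same kind exactly when the generic fibers are isomorphic (Theorem \ref{thm.main}). We make no assumption on the dimension of $B$, on the singularities of $X$, or on the degenerate fibers. The statement is false with any constant smaller than $28$ (Corollary \ref{cor.optimal}).

For $B=\bP^1$, condition \eqref{eqn.cond} reads $h\ge 56$. In this range two threefolds from \cite{HKT} are birational only if they are isomorphic. Thus the spaces of families in that paper, taken modulo automorphisms of the base, parametrize birational classes (Theorem \ref{thm.threefolds}). For $h>56$ these threefolds carry no pencil of surfaces of Kodaira dimension zero, while some of height $56$ carry a pencil of K3 surfaces. We do not determine the least height from which the classification of Mori fiber structures holds over $\bP^1$. It fails at $h=28$, and the heights $30\le h\le 54$ remain open.

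These results follow from a subadditivity theorem. Let $W\to B$ be a smooth model of $X$ and $M$ a nef divisor on $W$. If $K_W+M$ is pseudoeffective on the generic fiber, then
\begin{equation}
\label{eqn.sub}
K_{W/B}+M-\tfrac1{28}\lambda\quad\text{is pseudoeffective on $W$.}
\end{equation}
The proof has one case for each kind of Mori model of $X_K$. As in the work of Sarkisov and Pukhlikov, we use the self-intersection of a mobile linear system. We do not, however, analyze its singularities in special fibers. In the Del Pezzo case that analysis is replaced by K-semistability and semipositivity, a combination used by Codogni and Patakfalvi \cite{CP} to study the CM line bundle. In the conic bundle case we average Sarkisov's formula with the canonical bundle formula. Both arguments give the constant $28$.

Section \ref{sec.height} relates the height to the spectral cover, and Section \ref{sec.generic} recalls the Mori models of the generic fiber. Two local inequalities are proved in Section \ref{sec.local}. Sections \ref{sec.dp} and \ref{sec.ruled} contain the estimates over curves, and Section \ref{sec.curves} passes from curves to arbitrary bases. We prove \eqref{eqn.sub} in Section \ref{sec.sub}. The main theorems are stated and proved in Section \ref{sec.main}, and Section \ref{sec.examples} gives the examples showing that the constants are optimal. An Appendix supplies a base change lemma.

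\section{Spectral cover and height}
\label{sec.height}

Divisors have rational coefficients, and $\sim$ denotes $\bQ$-linear equivalence. We often omit pullbacks from the notation. A divisor on the total space of a fibration is \emph{horizontal} if all of its components dominate the base, and \emph{vertical} if none does. A \emph{Mori fiber space} is a fibration $Y\to T$ of normal projective varieties with $\dim T<\dim Y$, such that $Y$ is terminal and $\bQ$-factorial, $\rho(Y/T)=1$, and $-K_Y$ is relatively ample. The letter $C$ denotes a smooth projective complex curve, and $f$ the class of a fiber over $C$.

Let $F$ be a smooth Del Pezzo surface of degree $4$ over a field $K\supset\bC$. The quadrics containing $F\subset\bP^4$ form a pencil $\bP^1_K$. The singular ones form a reduced divisor $D\subset\bP^1_K$ of degree $5$, the \emph{spectral divisor}. Their families of planes form a double cover $\tilde D\to D$. A binary quintic has invariants $J_4,J_8,J_{12}$, which vanish together exactly when there is a root of multiplicity at least $3$ \cite[\S 5]{HKT}. Their values on $D$ define a $K$-point of $\bP(1,2,3)$.

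When $K=\bC(B)$, we always take $B$ smooth and projective, and such that this point extends to a morphism $\mu$. We put $\lambda=\mu^*\cO(1)$. Whether $28K_B+\lambda$ is pseudoeffective, or big, does not depend on the choice of $B$.

\begin{defi}
The \emph{height} of a Del Pezzo surface $F$ of degree $4$ over $\bC(C)$ is $h(F)=\deg\lambda$.
\end{defi}

Let $S\to C$ be a $\bP^1$-bundle. For a divisor $\Gamma$ of degree $d$ on the fibers, define $\hgt(\Gamma)$ by the numerical equivalence
\[
\Gamma\equiv -\tfrac d2K_{S/C}+\hgt(\Gamma)f.
\]
Since $K_{S/C}^2=0$, divisors of degrees $d$ and $d'$ satisfy
\begin{equation}
\label{eqn.int}
\Gamma\cdot\Gamma'=d\hgt(\Gamma')+d'\hgt(\Gamma).
\end{equation}

\begin{lemm}
\label{lem.htD}
Let $S\to C$ be any $\bP^1$-bundle whose generic fiber is the pencil of quadrics of $F$, and let $D\subset S$ be the closure of the spectral divisor. Then $h(F)\le 4\hgt(D)$.
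\end{lemm}

\begin{proof}
Write $S=\bP(\cE)$, so that $D$ is given by a section of $\Sym^5\cE\otimes\cN$ for a line bundle $\cN$. Then $\hgt(D)=\frac52\deg\cE+\deg\cN$. The invariant $J_{4i}$ is a section of the $i$-th power of $(\det\cE)^{10}\otimes\cN^4$, a line bundle of degree $4\hgt(D)$. In its sixth power, $J_4^6,J_8^3,J_{12}^2$ generate a subsheaf isomorphic to $\mu^*\cO(6)$.
\end{proof}

The next lemma shows that our height agrees with that of \cite{HT,HKT} for the families with square-free discriminant considered there. The computation follows \cite[Appendix]{HKT}.

\begin{lemm}
\label{lem.K3h}
Let $\cX\to C$ be a family of intersections of two quadrics in $\bP^4$, with smooth generic fiber $F$. Suppose that no fiber has a quintic with a triple root. Then $K_{\cX/C}^3=h(F)$.
\end{lemm}

\begin{proof}
Let $\cV$ be the direct image of $\omega_{\cX/C}^{-1}$, and let $\cI\subset\Sym^2\cV$ be the bundle of quadrics. Adjunction gives $\deg\cI=\deg\cV$. Therefore
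\[
(-K_{\cX/C})^3=4\deg\cV-2\deg\cI=2\deg\cV.
\]
The determinant is a section of $\Sym^5\cI^\vee\otimes(\det\cV)^2$ whose invariants have no common zero. So $h(F)=8\deg\cV-10\deg\cI=-2\deg\cV$.
\end{proof}

\section{Mori models of the generic fiber}
\label{sec.generic}

Let $X_K$ be a Del Pezzo surface of degree $4$ and Picard rank one. Suppose that $x\in X_K(K)$. Then $x$ lies on no line, since the sum of the lines through $x$ would be a Galois invariant class of degree $1$ or $2$. The line joining $x$ to another point of $X_K$ lies on a unique quadric of the pencil. This defines a conic bundle
\begin{equation}
\label{eqn.conic}
\mathrm{Bl}_xX_K\to\bP^1_K,
\end{equation}
whose fiber over a quadric $Q$ is the conic of lines in $Q$ through $x$. Its discriminant is the spectral divisor $D$. Its generic fiber is obtained by splitting a hyperbolic plane off the generic quadratic form of the pencil. By Witt cancellation this conic does not depend on $x$, and we call it the \emph{spectral conic}.

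The following theorem combines Iskovskikh's classification of links \cite{Is} with the result of Shramov and Trepalin \cite{ST} that a Del Pezzo surface of degree $4$ birational to $X_K$ is isomorphic to it. Another proof of the latter is given by Elagin \cite{El}.

\begin{theo}
\label{thm.models}
Every Mori fiber space over $K$ birational to $X_K$ is isomorphic either to $X_K$ or to a conic bundle \eqref{eqn.conic}.
\end{theo}

\section{Mobile linear systems on surfaces}
\label{sec.local}

In this section the ground field is algebraically closed of characteristic zero. Let $\varphi\colon V\to F$ be a birational morphism of smooth projective surfaces. Let $M$ be a divisor on $V$ for which the exceptional divisor
\begin{equation}
\label{eqn.can}
K_V+M-\varphi^*(K_F+\varphi_*M)
\end{equation}
is effective. Let $\cL\subset|nM|$ be a base point free linear system, with $n\ge2$. Let $\Delta$ be $1/n$ times the image in $F$ of a general member of $\cL$.

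Part (i) below is a variant of Corti's inequality \cite[Thm.\ 3.1]{Co}. Part (ii) is a case of the bound of Han, Jiang, and Luo for conic bundles \cite{HJL}.

\begin{lemm}
\label{lem.local}
\emph{(i)} If $\Delta^2\le4$, then $(F,\frac54\Delta)$ is log canonical.

\noindent
\emph{(ii)} If $F$ is a conic bundle and $\Delta$ has degree $2$ on its fibers, then $(F,\Delta+\frac12\Phi)$ is log canonical for every fiber $\Phi$.
\end{lemm}

\begin{proof}
Let $\fb$ be the base ideal of $\varphi_*\cL$, which has finite cosupport, and put $\fa=\fb^{1/n}$. The effectivity of \eqref{eqn.can} gives $\ord_x\fa\le1$ at every point $x$. Along a smooth fiber that misses the base locus, $\Delta+\frac12\Phi$ has multiplicity at most $1$. So (ii) concerns only finitely many fibers. By Bertini's theorem, it suffices to prove both statements with $\fa$ in place of $\Delta$.

We use Kawakita's theorem \cite[Thm.\ 1]{Ka}: for a log canonical pair on a smooth surface, a divisor computing the minimal log discrepancy at a point is obtained by a weighted blow-up. Let $v$ be the valuation of a weighted blow-up at $x$, with weights $p\ge q$. Its log discrepancy is $p+q$, and for local equations $g,g'$ we have
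\[
v(g)\le p\ord_x g,\qquad v(g)v(g')\le pq\,(g\cdot g')_x.
\]
In particular $v(\fa)\le p$.

(i) Suppose that the log canonical threshold $\tau$ of $\fa$ is less than $5/4$. There is then a valuation as above with $\tau v(\fa)=p+q$. As $v(\fa)\le p$, we get $p>4q$. Intersecting two general members of the linear system yields the contradiction
\[
4\ge\frac{v(\fa)^2}{pq}=\frac{(p+q)^2}{\tau^2pq}>\frac{16}{25}\cdot\frac{25}{4}=4.
\]

(ii) Suppose that the log canonical threshold of $\Phi$ with respect to $(F,\fa)$ is less than $1/2$. Since $\Phi$ is reduced, this threshold is attained over a point. We obtain a valuation with $p+q<\alpha+\beta$, where $\alpha=v(\fa)$ and $\beta=\frac12v(\Phi)$. The multiplicity of $\Phi$ is at most $2$, so $\alpha,\beta\le p$. From $\Delta\cdot\Phi=2$ we get $\alpha\beta\le pq$. Now $(p-\alpha)(p-\beta)\ge0$ gives $\alpha+\beta\le p+q$, a contradiction.
\end{proof}

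We will apply the lemma to geometric generic fibers of complex fibrations, with $\cL$ spanned by a complex linear system. The complex members are Zariski dense in $\cL$, so a general complex member may be used for $\Delta$.

\section{Del Pezzo fibrations over curves}
\label{sec.dp}

In this section $F$ is a smooth Del Pezzo surface of degree $4$ over $\bC(C)$, of arbitrary Picard rank. The first lemma is an instance of the principle that K-semistable models minimize the CM degree; see \cite{BX,Ha}. We include a proof of the form that we need.

\begin{lemm}
\label{lem.CM}
Let $Z\to C$ be a normal projective model of $F$ such that $L=-K_{Z/C}$ is $\bQ$-Cartier and relatively ample. Then $L^3\le-h(F)$.
\end{lemm}

\begin{proof}
By semistable reduction in Geometric Invariant Theory, there is a finite cover $C'\to C$ over which $F$ extends to a family $\cX\to C'$ of polystable intersections of two quadrics. These have at most $\mathsf A_1$-singularities, and their quintics have no triple root. They carry K\"ahler-Einstein metrics, so they are K-semistable \cite{MM,OSS}.

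Let $Z'$ be the normalization of $Z\times_CC'$, and let $L'$ be the pullback of $L$. The ramification formula gives $L'\le-K_{Z'/C'}$. By Lemma \ref{lem.K3h}, it suffices to prove $L'^3\le(-K_{\cX/C'})^3$. For divisible $m$, let $\cV_m$ and $\cV'_m$ be the direct images on $C'$ of $-mK_{\cX/C'}$ and $mL'$. These bundles have the same rank $N=O(m^2)$, and they coincide outside a finite set that does not depend on $m$. By Riemann-Roch, we must show that
\begin{equation}
\label{eqn.deg}
\deg\cV'_m\le\deg\cV_m+o(m^3).
\end{equation}

Fix $b\in C'$, with uniformizer $t$. Choose a local basis $s_1,\dots,s_N$ of $\cV_m$ and integers $e_i$ such that the $t^{-e_i}s_i$ form a local basis of $\cV'_m$. The contribution of $b$ to $\deg\cV'_m-\deg\cV_m$ is $\sum e_i$. Near $\cX_b$, put
\[
\Sigma=\frac1{mN}\sum_i\mathrm{div}(s_i).
\]
Fix a component $G$ of $Z'_b$. Let $r$ be its multiplicity, and $a$ its discrepancy over $\cX$. Each $t^{-e_i}s_i$ is regular along $G$ as a section of $-mK_{Z'/C'}$, which means that $\ord_G\mathrm{div}(s_i)-ma-re_i\ge0$. Summing over $i$,
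\begin{equation}
\label{eqn.sum}
r\sum e_i\le mN(\ord_G\Sigma-a).
\end{equation}

The restriction of $\Sigma$ to $\cX_b$ is a basis type divisor. Since $\cX_b$ is K-semistable, there are numbers $\delta_m>0$, with $\lim\delta_m\ge1$, such that $\delta_m$ times any basis type divisor of level $m$ is log canonical \cite{FO,BJ}. By inversion of adjunction, $(\cX,\cX_b+\delta_m\Sigma)$ is log canonical near $\cX_b$. Hence $\delta_m\ord_G\Sigma\le a+1-r\le a$, and in particular $a\ge0$. The right side of \eqref{eqn.sum} is therefore at most $mNa(\delta_m^{-1}-1)$. This proves \eqref{eqn.deg}.
\end{proof}

\begin{lemm}
\label{lem.nef}
Let $Z\to C$ be a fibration with $Z$ normal and projective, and let $\Delta$ be an effective horizontal divisor. Suppose that $K_{Z/C}+\Delta$ is $\bQ$-Cartier and relatively ample, and that $(Z,\Delta)$ is klt over the generic point of $C$. Then $K_{Z/C}+\Delta$ is nef.
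\end{lemm}

\begin{proof}
On a log resolution $\hat Z$, let $\hat\Delta$ be the positive horizontal part of the crepant pullback of $\Delta$. The pair $(\hat Z,\hat\Delta)$ is klt. For divisible $m$, the direct image of $m(K_{\hat Z/C}+\hat\Delta)$ is weakly positive \cite[Thm.\ 1.1]{Fu}, so it is a nef vector bundle on $C$. It is a subsheaf of full rank of the direct image of $m(K_{Z/C}+\Delta)$, which is therefore nef as well. For large $m$, the pullback of this bundle surjects onto $\cO_Z(m(K_{Z/C}+\Delta))$.
\end{proof}

\begin{prop}
\label{prop.dp}
Let $V\to C$ be a smooth projective threefold whose generic fiber has a birational morphism $\varphi\colon V_\eta\to F$. Let $M$ be a semiample divisor on $V$ that is ample on $V_\eta$. Suppose that $K_{V_\eta}+M\sim E_\eta$, where $E_\eta$ is effective with support equal to the exceptional locus of $\varphi$. Then
\[
K_{V/C}+M\sim\Gamma+E,
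\]
where $E$ is an effective divisor extending $E_\eta$, and $\Gamma$ is a divisor on $C$ of degree at least $h(F)/28$.
\end{prop}

\begin{proof}
Let $\Delta$ be $1/n$ times a general member of $|nM|$, with $n$ large and divisible. The pair $(V,\Delta)$ is klt and $\Delta$ is big over $C$, so it has a good minimal model $(V_1,\Delta_1)$ over $C$ \cite{BCHM}. On the generic fiber, exactly the components of $E_\eta$ are contracted. Thus $V_1$ has generic fiber $F$. The relatively semiample divisor $K_{V_1/C}+\Delta_1$ is trivial on $F$, so it is equivalent to a divisor $\Gamma$ from $C$. This gives the required decomposition. It remains to bound $\gamma=\deg\Gamma$.

For small $\epsilon>0$, let $Z\to C$ be the relative log canonical model of $(V_1,(1+\epsilon)\Delta_1)$. Over $C$, the log canonical class of this pair is equivalent to $-\epsilon K_{V_1}$. Hence $Z$ has generic fiber $F$, and $L=-K_{Z/C}$ is $\bQ$-Cartier and relatively ample. The transform of $\Delta$ satisfies
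\[
\Delta_Z\equiv L+\gamma f.
\]

By Lemma \ref{lem.local}(i), the pair $(Z,\tau\Delta_Z)$ is klt over the generic point of $C$ for $1<\tau<5/4$. By Lemma \ref{lem.nef}, the class
\[
K_{Z/C}+\tau\Delta_Z\equiv(\tau-1)L+\tau\gamma f
\]
is nef. Letting $\tau$ tend to $5/4$, we find that $L+5\gamma f$ is nef.

The map $V\dra Z$ extracts no divisors, so the transform of $|nM|$ has no fixed components. Thus $\Delta_Z^2$ is the class of an effective cycle. Using $L^2\cdot f=4$ and Lemma \ref{lem.CM}, we obtain
\[
0\le(L+\gamma f)^2\cdot(L+5\gamma f)=L^3+28\gamma\le28\gamma-h(F).\qedhere
\]
\end{proof}

\section{Spectral curves in ruled surfaces}
\label{sec.ruled}

We keep the surface $F$ of the previous section.

\begin{prop}
\label{prop.ruled}
Let $V\to C$ be a smooth projective surface whose generic fiber is the pencil of quadrics of $F$, and let $D\subset V$ be the closure of the spectral divisor. Let $G$ be an effective horizontal divisor of degree $9/7$ on the fibers, with all coefficients at most $9/14$. Then
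\[
K_{V/C}+\tfrac17D+G\sim\Gamma+E,
\]
where $E$ is effective and vertical, and $\Gamma$ is a divisor on $C$ of degree at least $h(F)/28$.
\end{prop}

\begin{proof}
The divisor $\Xi=\frac17D+G$ has degree $2$ on the fibers. Since $K_V\cdot f=-2$, the $(-1)$-curves in a reducible fiber have total multiplicity at least $2$. One of them, $e$, therefore satisfies $\Xi\cdot e\le1$. When we contract $e$, the divisor $K_V+\Xi$ is the pullback of its image plus the effective divisor $(1-\Xi\cdot e)e$. So we may assume that $V$ is a $\bP^1$-bundle. Then $K_{V/C}+\Xi\sim\Gamma$, with
\[
\deg\Gamma=\tfrac17\hgt(D)+\hgt(G).
\]
By Lemma \ref{lem.htD}, it suffices to show that $\hgt(G)\ge0$.

This is clear unless some horizontal curve $\xi$ has $\hgt(\xi)=-\nu<0$. In that case $\xi^2<0$, so $\xi$ is a section. By \eqref{eqn.int}, any other horizontal curve of degree $d$ has $\hgt\ge d\nu$. If $c$ is the coefficient of $\xi$ in $G$, then $\hgt(G)\ge\nu(\frac97-2c)\ge0$.
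\end{proof}

\section{Restriction to curves}
\label{sec.curves}

Let $W\to B$ be a fibration of smooth projective varieties, smooth over a dense open set $U\subset B$. Let $g\colon C\to B$ be a morphism, possibly constant, whose image meets $U$. By a \emph{pullback} of $W$ along $g$ we mean a smooth projective variety $V$ with a morphism $V\to W\times_BC$ that is an isomorphism over $g^{-1}(U)$.

\begin{lemm}
\label{lem.curves}
Let $A$ be a divisor on $W$, and $R\subsetneq W$ a closed subset. Suppose that, for every $g$ as above, there is a pullback $V$ on which
\[
K_{V/C}+A\sim\Gamma+E.
\]
Here $\Gamma$ is a divisor of nonnegative degree on $C$, and $E$ is an effective divisor whose horizontal components map into $R$. Then $K_{W/B}+A$ is pseudoeffective.
\end{lemm}

\begin{proof}
By \cite{BDPP}, a divisor is pseudoeffective if it has nonnegative degree on the members of every covering family of curves. So it suffices to consider a map $C\to W$ whose image meets $W_U\smallsetminus R$. Let $g\colon C\to B$ be the composite, and let $Y$ be the normalization of the component of $W\times_BC$ that dominates $C$. Push the given equivalence forward from $V$ to $Y$. By Lemma \ref{lem.basechange} of the Appendix,
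\[
(K_{W/B}+A)|_Y\sim\Gamma+E',
\]
where $E'$ is effective and $\bQ$-Cartier, with horizontal components mapping into $R$. Our curve lifts to a section of $Y\to C$ that is not contained in the support of $E'$. Hence it has nonnegative degree.
\end{proof}

\section{Subadditivity}
\label{sec.sub}

From now on $K=\bC(B)$, and $X_K$ is a Del Pezzo surface of degree $4$ and Picard rank one.

\begin{theo}
\label{thm.sub}
Let $W\to B$ be a fibration with $W$ smooth and projective, whose generic fiber $W_K$ is birational to $X_K$. Let $M$ be a nef divisor on $W$ such that $K_W+M$ is pseudoeffective on $W_K$. Then $K_{W/B}+M-\frac1{28}\lambda$ is pseudoeffective.
\end{theo}

\begin{proof}
The conclusion is preserved under limits and under adding nef divisors to $M$. We may therefore assume that $M$ is ample and, after scaling it down, that $K_{W_K}+M$ lies on the boundary of the pseudoeffective cone. The scaling factor is rational by the minimal model program for surfaces. This program, run over $K$ with scaling of $M$, gives a birational morphism
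\[
\varphi\colon W_K\to F
\]
to a Mori fiber space. The divisor $K_F+\varphi_*M$ is nef and trivial on the fibers of the Mori fibration, and
\[
E_K=K_{W_K}+M-\varphi^*(K_F+\varphi_*M)
\]
is effective and exceptional.

Extend $\varphi^*\varphi_*M$ to a divisor $M'$ on $W$, and replace $M$ by $(1-\epsilon)M+\epsilon M'$ for small $\epsilon>0$. This keeps $M$ ample and does not change $\varphi_*M$. It makes the support of $E_K$ equal to the whole exceptional locus. By Theorem \ref{thm.models} there are two cases.

\medskip
\noindent\textbf{Del Pezzo case}: $F\cong X_K$, and $K_{W_K}+M\sim E_K$.

Spread out $\varphi$ and this equivalence over an open set $U\subset B$. Let $R$ be the closure of the support of $E_K$. If $U$ is small enough, Proposition \ref{prop.dp} applies to every pullback $V\to C$, and the height occurring there is $\deg g^*\lambda$. We conclude by Lemma \ref{lem.curves}, with $A=M-\frac1{28}\lambda$.

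\medskip
\noindent\textbf{Conic bundle case}: $F\to\bP^1_K$ has discriminant $D$.

Choose a smooth projective model $S\to B$ of $\bP^1_K$, and a birational morphism $W'\to W$ from a smooth variety, such that the conic bundle extends to a morphism $q\colon W'\to S$. By flattening \cite[Lem.\ 7.3]{Vi}, we may assume that every divisor whose image in $S$ has codimension at least $2$ is exceptional over $W$. We write $D$ also for the closure of the spectral divisor in $S$. Horizontality of divisors on $S$ refers to $S\to B$, and their degrees are taken on $\bP^1_K$.

Since $K_{W'}+M$ is trivial on the generic fiber of $q$, we can write
\begin{equation}
\label{eqn.Theta}
K_{W'/S}+M\sim q^*\Theta+E,
\end{equation}
with $E$ vertical for $q$. We normalize $E$ so that, over the generic point of each prime divisor of $S$, it is effective and omits some component of the fiber. The pushforward of $E$ to $W$ is then effective. On $W'_K$, the divisor $E$ is the difference between $K_{W'}+M$ and the pullback of $K_F+\varphi_*M$. As the latter is nef, $\deg\Theta\ge2$. We construct two effective representatives of $\Theta$, the second up to a small error.

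The first comes from Sarkisov's argument \cite{Sa}. Over the local ring of a prime divisor of $S$, the scheme $W'$ is a regular surface. If its closed fiber is reducible, then some component $e$ satisfies $K_{W'}\cdot e<0$ and $(K_{W'}+M)\cdot e\le0$. Indeed, $M$ is nef, so any component that is negative for $K_{W'}+M$ will do. If there is none, then $K_{W'}+M$ is trivial on every component, and we take one that is negative for $K_{W'}$. Contracting such components in turn leads to a conic bundle. The divisor $K_{W'}+M$ exceeds the pullback of its image by an effective exceptional divisor, which must be $E$. Over horizontal divisors of $S$ we use $F$ as this model.

These local models glue to a conic bundle $q^\circ\colon X^\circ\to S^\circ$ with smooth total space, where $S\smallsetminus S^\circ$ has codimension at least $2$. Its discriminant $D^\circ$ contains $D\cap S^\circ$. On $X^\circ$ we have $M\sim-K_{X^\circ/S^\circ}+\Theta$, and the transform of $|nM|$ has no fixed components. The standard formula $q^\circ_*(K_{X^\circ/S^\circ}^2)\sim-D^\circ$ shows that
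\[
q^\circ_*(M^2)\sim4\Theta-D^\circ,
\]
and the left side is effective. Hence
\begin{equation}
\label{eqn.first}
\Theta\sim\tfrac14D+G_1,\qquad G_1\ge0,\qquad\deg G_1\ge\tfrac34.
\end{equation}

For the second representative, let $\Delta$ be $1/n$ times a general member of $|nM|$ on $W'$. The canonical bundle formula (\cite{Kaw}, \cite[Thm.\ 0.2]{Am}), applied to $(W',\Delta-E)\to S$, gives
\[
\Theta\sim\sum_P(1-c_P)P+\Psi.
\]
Here $c_P$ is the log canonical threshold of $q^*P$ with respect to $(W',\Delta-E)$ over the generic point of the prime divisor $P$. The divisor $\Psi$ is the pushforward of a nef divisor on a higher birational model of $S$. Our normalization of $E$ gives $c_P\le1$. Over $K$ the pair is crepant to $F$ with the image of $\Delta$. So $c_P\ge\frac12$ for horizontal $P$, by Lemma \ref{lem.local}(ii).

Let $A$ be any ample divisor on $S$. Then $\Psi+A$ is the pushforward of an ample divisor. It is therefore equivalent to an effective divisor with arbitrarily small coefficients, having no component in common with $\sum(1-c_P)P$. Hence
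\begin{equation}
\label{eqn.second}
\Theta+A\sim G_2,\qquad G_2\ge0,\qquad\deg G_2\ge2,
\end{equation}
where the horizontal coefficients of $G_2$ are at most $\frac12$.

Scale down the horizontal parts of $G_1$ and $G_2$ to divisors $G_1'$ and $G_2'$ of degrees exactly $\frac34$ and $2$. Put $G=\frac47G_1'+\frac37G_2'$. This divisor has degree $\frac97$, and its coefficients are at most
\[
\tfrac47\cdot\tfrac34+\tfrac37\cdot\tfrac12=\tfrac9{14}.
\]
By \eqref{eqn.first} and \eqref{eqn.second}, the class $\Theta+\frac37A-\frac17D-G$ is effective.

Choose $U\subset B$ over which $X_K$ extends to a smooth family, $S$ is its pencil of quadrics, and the support of $D+G$ is \'etale. On any pullback of $S$ to a curve, the horizontal parts of $D$ and $G$ satisfy the hypotheses of Proposition \ref{prop.ruled}, and their vertical parts are effective. By Lemma \ref{lem.curves},
\[
K_{S/B}+\tfrac17D+G-\tfrac1{28}\lambda
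\]
is pseudoeffective. Letting $A$ tend to zero, we see that $K_{S/B}+\Theta-\frac1{28}\lambda$ is pseudoeffective. We substitute this into \eqref{eqn.Theta} and push forward to $W$.
\end{proof}

\section{Maps to Mori fiber spaces}
\label{sec.main}

\begin{theo}
\label{thm.main}
Let $\pi\colon X\to B$ be a fibration whose generic fiber $X_K$ is a Del Pezzo surface of degree $4$ and Picard rank one. Suppose that $28K_B+\lambda$ is pseudoeffective. Let $X\dra Y$ be a birational map to the total space of a Mori fiber space $Y\to T$. Then $\pi$ factors through a rational map $T\dra B$, and one of the following holds:
\begin{itemize}
\item[(i)] $T\dra B$ is birational, and the generic fiber of $Y\to T$ is isomorphic to $X_K$;
\item[(ii)] $X_K(K)\ne\emptyset$, the variety $T$ is birational over $B$ to the pencil of quadrics, and the generic fiber of $Y\to T$ is the spectral conic.
\end{itemize}
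In particular, let $X'\to B'$ be any fibration whose generic fiber is a Del Pezzo surface of degree $4$ and Picard rank one. Then $X'$ is birational to $X$ if and only if the two generic fibers are isomorphic over some $\bC$-isomorphism $\bC(B)\cong\bC(B')$.
\end{theo}

\begin{proof}
Let $W$ be a smooth projective variety with birational morphisms to $X$ and $Y$, and denote the second by $\psi$. Let $H$ be the pullback to $W$ of a very ample divisor on $B$, and put $H_Y=\psi_*H$.

Suppose that $\pi$ is not constant on the general fiber of $Y\to T$. Then $H_Y$ restricts to a nonzero effective class on this fiber, so it is relatively ample. Choose $\epsilon>0$ so small that $-(K_Y+\epsilon H_Y)$ is relatively ample and
\[
K_W+\epsilon H=\psi^*(K_Y+\epsilon H_Y)+E,\qquad E\ge0.
\]
The second condition can be met because $Y$ is terminal. Choose an ample divisor $A$ on $T$ such that $A-K_Y-\epsilon H_Y$ is ample on $Y$, and let $M$ be the pullback of this divisor to $W$. Then
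\[
K_W+M+\epsilon H\sim A+E.
\]
Since $H$ is trivial on $W_K$, the divisor $K_W+M$ is pseudoeffective on $W_K$. By Theorem \ref{thm.sub} and our hypothesis,
\[
K_W+M=\left(K_{W/B}+M-\tfrac1{28}\lambda\right)+\left(K_B+\tfrac1{28}\lambda\right)
\]
is pseudoeffective. But its pushforward $A-\epsilon H_Y$ is negative on the curves in the fibers of $Y\to T$, which cover $Y$. This contradiction shows that $\pi$ factors through $T$.

The field $K$ is algebraically closed in $\bC(X)$. If $\dim T=\dim B$, it follows that $\bC(T)=K$, and the generic fiber of $Y$ is a Del Pezzo surface of Picard rank one over $K$. Otherwise $\bC(T)$ is the function field of a curve over $K$, and the generic fiber of $Y$ extends to a relatively minimal conic bundle over that curve. In both cases Theorem \ref{thm.models} applies. For the last assertion, run the minimal model program over $B'$ on a resolution of $X'$. This gives a Mori fiber space with the same generic fiber.
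\end{proof}

\begin{theo}
\label{thm.trivial}
In the setting of Theorem \ref{thm.main}, suppose that $28K_B+\lambda$ is big. Let $X\dra T$ be a dominant rational map whose general fiber is birational to a projective variety with canonical singularities and torsion canonical class. Then $\pi$ factors through $T$.
\end{theo}

\begin{proof}
We may take $T$ projective. Choose a smooth model $W$ with morphisms to $B$ and $T$, and define $H$ as before. For a sufficiently ample divisor $A$ on $T$, a pluricanonical form on the generic fiber of $W\to T$ extends to a section of a multiple of $K_W+A$. We apply Theorem \ref{thm.sub} with $M=A$. As $28K_B+\lambda$ is big, $K_W+A-\epsilon H$ is pseudoeffective for some $\epsilon>0$.

Hence $K_\Phi-\epsilon H$ is pseudoeffective on a very general fiber $\Phi$ of $W\to T$. Push this class forward to the model of $\Phi$ with torsion canonical class. We find that the mobile system $|H|$ is trivial there, so $\pi$ is constant on $\Phi$.
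\end{proof}

We now return to the families over $\bP^1$ of \cite{HKT}. In that paper, Condition $(\mathrm{G1})$ says that the discriminant is square-free, and Condition $(\mathrm{G2})$ that the monodromy group of the lines is $W(\mathsf D_5)$. A family satisfying both is a smooth Mori fiber space.

\begin{theo}
\label{thm.threefolds}
Let $X\to\bP^1$ be a family of Del Pezzo surfaces of degree $4$ that satisfies $(\mathrm{G1})$ and $(\mathrm{G2})$ and has height $h\ge56$.
\begin{itemize}
\item[(i)] Up to isomorphism of generic fibers, exactly two Mori fiber spaces are birational to $X$. They are $X\to\bP^1$ and the conic bundle given by the spectral conic.
\item[(ii)] If $X'\to\bP^1$ satisfies $(\mathrm{G1})$ and $(\mathrm{G2})$, and $X'$ is birational to $X$, then the two families are isomorphic over an automorphism of $\bP^1$.
\item[(iii)] $\Bir(X_K)$ is a normal subgroup of finite index in $\Bir(X)$.
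\item[(iv)] If $h>56$, then $X$ has no pencil whose general member is an irreducible surface of Kodaira dimension zero. Moreover, the general fiber of any rational genus one fibration on $X$ lies in a fiber of $X\to\bP^1$.
\end{itemize}
\end{theo}

\begin{proof}
The class $28K_{\bP^1}+\lambda$ has degree $h-56$. The surface $X_K$ has a rational point by the Tsen-Lang theorem, so (i) follows from Theorem \ref{thm.main}.

In (ii), Theorem \ref{thm.main} allows us to identify the generic fibers after an automorphism of $\bP^1$. This identifies the spectral divisors, with their embeddings and their double covers, over the generic point. The stack of binary quintics with at most double roots is separated \cite[\S 5]{HKT}. So the identification extends to the spectral curves in their Hirzebruch surfaces, and to the \'etale double covers. By the equivalence of categories in \cite[\S 10]{HKT}, these data determine the family.

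By Theorem \ref{thm.main}, there is a homomorphism $\Bir(X)\to\PGL_2(\bC)$ with kernel $\Bir(X_K)$. Its image preserves the nonconstant map $\mu$, so it is finite. This gives (iii). Finally, (iv) follows from Theorem \ref{thm.trivial}, since the general fiber of $X\to\bP^1$ is rational.
\end{proof}

\section{Examples at the boundary}
\label{sec.examples}

Equality in Lemma \ref{lem.local}(i) is attained by an anticanonical pencil with four infinitely near base points. We construct families that carry such a pencil.

Consider $\bA^9$ with coordinates $e,p_2,p_4,p_6,r_2,r_4,r_6,s_4,s_6$. We give $e$ weight $1$, and each other coordinate the weight shown by its index. The quadrics
\begin{align*}
Q&=x_3x_5-x_4^2+p_6x_1^2+2r_6x_1x_2+s_6x_2^2,\\
Q'&=x_3^2-x_1x_5+p_2x_1x_3+2r_2x_2x_3+2ex_2x_4\\
&\qquad+p_4x_1^2+2r_4x_1x_2+s_4x_2^2
\end{align*}
are homogeneous of weights $6$ and $4$ when $x_1,\dots,x_5$ have weights $0,0,2,3,4$. Put
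\begin{gather*}
P=t^3+p_2t^2+p_4t+p_6,\\
R=r_2t^2+r_4t+r_6,\qquad S=e^2t^2+s_4t+s_6.
\end{gather*}
The coefficient of $x_5$ in $Q+tQ'$ is $x_3-tx_1$. On the hyperplane $x_3=tx_1$, the form $Q+tQ'$ becomes
\begin{equation}
\label{eqn.ternary}
Px_1^2+2Rx_1x_2+Sx_2^2-(x_4-etx_2)^2.
\end{equation}
So the determinant of the pencil is a constant multiple of the quintic $PS-R^2$. Its coefficients have weights $2,4,\dots,12$, and $J_{4i}$ has weight $28i$.

\begin{lemm}
\label{lem.universal}
Outside a subset of codimension $2$ in $\bA^9$, the quintic has at least four distinct roots in $\bP^1$, and the spectral cover $D$ is smooth. The double cover $\tilde D$ is irreducible.
\end{lemm}

\begin{proof}
Suppose that $e\ne0$. The quintic and $R$ together determine $PS$, and so determine $P$, $S$, and $e$ up to finitely many choices. Thus the map to the six-dimensional space of quintics has fibers of dimension at most $3$. It is dominant, and the preimage of a subset of codimension $2$ has codimension at least $2$. At a general point of $\{e=0\}$ the roots are distinct, as one sees by taking $R=0$.

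On $\bA^9\times\bA^1$ we may use $P,R,S$ as coordinates in place of $p_6,r_6,s_6$. Then $D$ is the product of the cone $PS=R^2$ with an affine space. Its singular locus has image of codimension at least $2$ in $\bA^9$. By \eqref{eqn.ternary}, the cover $\tilde D$ is obtained by adjoining $\sqrt P$, and $P$ is not a square in the function field of the cone.
\end{proof}

Fix $N,k\ge1$. For each coordinate of weight $w$, substitute a general form of degree $kw$ on $\bP^N$. This gives a fibration $X_{N,k}\to\bP^N$. Let $B\to\bP^N$ resolve its moduli map, and let $H$ be the hyperplane class.

\begin{prop}
\label{prop.examples}
The generic fiber of $X_{N,k}$ is smooth of Picard rank one. Furthermore:
\begin{itemize}
\item[(i)] For $c\ge20$, the class $cK_B+\lambda-(28k-c(N+1))H$ is effective.
\item[(ii)] There is a rational map $y\colon X_{N,k}\dra\bP^1$ whose general fiber is birational to a smooth elliptic fibration over $\bP^N$ with canonical class $(k-N-1)H$.
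\item[(iii)] The family $X_{1,k}$ satisfies $(\mathrm{G1})$ and $(\mathrm{G2})$ and has height $28k$.
\end{itemize}
\end{prop}

\begin{proof}
The generic fiber is smooth because its quintic has distinct roots. By Bertini's theorem, the pullback of $\tilde D$ is irreducible when the forms dehomogenize to general polynomials of degree one. It is then irreducible for general forms, since a splitting would specialize. So the Galois group is transitive on the ten conic classes. Their projections to the orthogonal complement of the canonical class form a basis together with its negative. Hence the Picard rank is one.

(i) Let $\fj=(J_4^6,J_8^3,J_{12}^2)$. By Lemma \ref{lem.universal}, its cosupport in $\bP^N$ has codimension at least $2$. Thus the class in (i) is
\[
\sum_E\left(c\,a_E-\tfrac16\ord_E\fj\right)E,
\]
where $E$ runs over the exceptional divisors of $B\to\bP^N$ and $a_E$ is the discrepancy. It suffices to show that $(\bP^N,\fj^{1/120})$ is canonical. On $\bA^9$, the invariant $J_4$ is a nonzero polynomial of ordinary degree at most $20$. So $\fj^{1/120}$ has order at most $1$ everywhere, and $(\bA^9,\fj^{1/120})$ is canonical. Evaluation is a smooth morphism to $\bA^9$ from the product of the space of forms with an affine chart of $\bP^N$. Canonicity is preserved by smooth pullback, and then by restriction to the fiber over a general choice of forms.

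(ii) Put $x_1=1$, $x_2=y$, $x_3=t$, and $z=x_4-ety$. The equation $Q'=0$ determines $x_5$. By \eqref{eqn.ternary}, the remaining equation is
\[
z^2=P(t)+2R(t)y+S(t)y^2.
\]
For fixed $y$ this is a Weierstrass equation over $\bP^N$, with coefficients of degrees $2k$, $4k$, and $6k$. Its projective model is smooth for $y=0$ by Bertini's theorem, hence for general $y$. Adjunction gives the canonical class.

(iii) By Lemma \ref{lem.universal} and Bertini's theorem, the spectral curve is smooth and simply branched. This is equivalent to $(\mathrm{G1})$ \cite[\S 7]{HKT}. As the spectral curve is irreducible, the monodromy group is $\mathfrak S_5$ or $W(\mathsf D_5)$, by the same reference. The irreducibility of $\tilde D$ excludes the first. The invariants have no common zero, so the height is $28k$.
\end{proof}

\begin{coro}
\label{cor.optimal}
\emph{(i)} For every $c<28$ there is a fibration as in Theorem \ref{thm.main}, but with $cK_B+\lambda$ big in place of \eqref{eqn.cond}, that is birational to a Mori fiber space $Y\to T$ such that $\pi$ does not factor through $T$.

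\noindent
\emph{(ii)} Such a Mori fiber space exists for the threefold $X_{1,1}$, of height $28$.

\noindent
\emph{(iii)} The threefold $X_{1,2}$, of height $56$, has a pencil whose general member is birational to a K3 surface.
\end{coro}

\begin{proof}
Take $k=N$. The canonical class of the general fiber of $y$ is not pseudoeffective. So the minimal model program over $\bP^1$ ends with a Mori fiber space $Y\to T$ such that $y$ factors through $T$ \cite{BCHM}. If $\pi$ also factored through $T$, then the general fibers of $Y\to T$ would lie in fibers of $(\pi,y)$. This is impossible, as these are curves of genus one. The case $N=1$ gives (ii).

For (i) we may assume $c\ge20$, since $\lambda$ is nef and is big in these examples. By Proposition \ref{prop.examples}(i), the class $cK_B+\lambda$ is big once $c<28N/(N+1)$. Part (iii) is Proposition \ref{prop.examples}(ii) with $N=1$ and $k=2$.
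\end{proof}

\begin{exam}
Proposition \ref{prop.examples}(i) also shows that $X_{N,k}$ satisfies \eqref{eqn.cond} for $k\ge N+1$. For $k\le N$ the proof of Corollary \ref{cor.optimal} applies unchanged. Thus, in every dimension, the conclusion of Theorem \ref{thm.main} holds for $X_{N,k}$ exactly when its hypothesis does.
\end{exam}

\appendix

\section{Base change for the relative canonical class}

The following lemma is standard for flat morphisms. We need it without flatness.

\begin{lemm}
\label{lem.basechange}
Let $\pi\colon W\to B$ and $g\colon C\to B$ be as in Section \ref{sec.curves}. Let $Y_0\subset W\times C$ be the component of $W\times_BC$ that dominates $C$, and let $Y$ be its normalization. Then $K_{W/B}|_Y-K_{Y/C}$ is equivalent to an effective vertical divisor.
\end{lemm}

\begin{proof}
The two classes are canonically identified over $U$, so the question is local. Let $b_1,\dots,b_n$ be local coordinates on $B$, and let $\Omega$ be a local generator of the canonical bundle of $W\times C$. The functions $u_i=\pi^*b_i-g^*b_i$ cut out $Y_0$ transversally at its generic point. Let $\rho$ be the Poincar\'e residue of $\Omega/(u_1\cdots u_n)$ on $Y_0$. It corresponds to a local generator of $(K_{W/B}+K_C)|_Y$. We must show that $\ord_G\rho\le0$ for every prime divisor $G\subset Y$.

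Complete the $u_i$ to a system of generators of the ideal of $Y_0$, and let $u'_1,\dots,u'_n$ be general linear combinations of these generators. They define a complete intersection that contains $Y_0$ as a generically reduced component. The corresponding residue $\rho'$ generates its dualizing sheaf. By duality, every regular canonical form on $Y$ is locally a multiple of $\rho'$. Hence $\ord_G\rho'\le0$.

Choose $n$ local coordinates on $W\times C$ for which the Jacobian minor $J$ of the $u_i$ is nonzero on $Y_0$. Let $J'$ be the same minor for the $u'_i$. Then $J\rho=J'\rho'$. The minor $J'$ depends polynomially on the coefficients of the linear combinations, and $J$ is one of its specializations. So $\ord_GJ'\le\ord_GJ$, and therefore $\ord_G\rho\le\ord_G\rho'\le0$.
\end{proof}

\end{document}
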